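\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\T}{\mathsf T}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cN}{\mathcal N}
\newcommand{\cB}{\mathcal B}
\newcommand{\ball}{\mathfrak b}
\newcommand{\Ws}{W_{\mathrm{site}}}
\newcommand{\We}{W_{\mathrm{edge}}}
\newcommand{\dev}{d_{\mathrm{ev}}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{The M\'ezard--Parisi ansatz for heavy-tailed spin glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
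We consider the mean-field spin glass with power law couplings of exponent $\alpha\in(1,2)$, at any temperature and in any nonzero external field. We prove that the joint law of the spins of independent Gibbs samples converges, with no perturbation of the Hamiltonian and no passage to a subsequence. The limit has the form predicted by M\'ezard and Parisi: the overlaps are those of a Ruelle cascade, and every multi-overlap is a deterministic function of the pairwise overlaps. We also prove that the M\'ezard--Parisi variational problem has a unique minimizing order parameter, which is this limit.
\end{abstract}

\maketitle

\section{Introduction}

The L\'evy spin glass of Cizeau and Bouchaud \cite{CB} is the Sherrington--Kirkpatrick model with couplings of infinite variance. Jagannath and Lopatto \cite{JL} proved that its free energy converges. Chen, Kim, and Sen \cite{CKS} then singled out the M\'ezard--Parisi ansatz and the behavior of the overlaps as the main open problems about it. The strong couplings form a sparse graph, so the order parameter is the whole family of multi-overlaps, as in diluted models. The ansatz \cite{MP} predicts that this family has a limit, that the samples are arranged in a tree according to their pairwise overlaps, and that this tree determines all other multi-overlaps. The last property is called \emph{reproducibility}. We prove these predictions for the model itself, in the presence of an external field.

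Fix $\alpha\in(1,2)$, $\beta>0$, and $h\in\R$. Let $J_{ij}$, $1\le i<j\le N$, be independent copies of a symmetric random variable with $\P(|J|\ge t)=C_0t^{-\alpha}$ for $t>1$. Set
\begin{equation}\label{e:H}
H(\sigma)=\sum_{i<j}x_{ij}\sigma_i\sigma_j+h\sum_i\sigma_i,\qquad x_{ij}=\beta N^{-1/\alpha}J_{ij},\qquad \sigma\in\{-1,1\}^N .
\end{equation}
Let $Z_N=\sum_\sigma e^{H(\sigma)}$, and let $\sigma^1,\sigma^2,\dots$ be independent samples (replicas) from the Gibbs measure $e^H/Z_N$, whose average we denote by $\la\cdot\ra$. The multi-overlap of a finite set $A$ of replicas is
\[
R_A=\frac1N\sum_{i=1}^N\prod_{a\in A}\sigma_i^a .
\]
Let $u=(u_{ab})_{a\ne b}$ be the overlap array of the Ruelle probability cascade whose overlap distribution is uniform on $[0,1]$ \cite{Ruelle,BS,Pbook}. This array is exchangeable and ultrametric, meaning that $u_{ac}\ge\min(u_{ab},u_{bc})$. We call its entries \emph{heights}.

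Our first result identifies the limit of the Gibbs measure.

\begin{theorem}\label{t:main}
For every $\alpha\in(1,2)$, $\beta>0$, and $h\neq0$, there exist a nondecreasing function $q\colon[0,1]\to[0,1]$ and deterministic measurable functions $g_1,g_2,\dots$, with $g_2$ the identity, such that under $\E\la\cdot\ra$,
\[
(R_A)_A\longrightarrow\Big(g_{|A|}\big((q(u_{ab}))_{a<b,\ a,b\in A}\big)\Big)_A\qquad\text{as }N\to\infty,
\]
in the sense of finite-dimensional distributions.
\end{theorem}

Joint moments of the spins are, up to $O(1/N)$, joint moments of multi-overlaps. So the entire array $(\sigma_i^a)$ converges in law.

Our second result concerns the variational formula for the free energy. A \emph{trial} $\Gamma$ consists of exponents $0<m_1\le\dots\le m_r=1$, a process $Y_0,\dots,Y_r$ with values in standard Borel spaces, and a spin $\sigma\in\{-1,1\}$ that is a function of the process. We call $Y_l$ the $l$-th step. Given the heights, generate one copy of the process for each replica as follows. All copies share $Y_0$. Copies $a$ and $b$ share the steps with $m_l\le u_{ab}$, and continue conditionally independently once they separate. The multi-overlaps of the trial are
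\[
Q^\Gamma_A=\E\Big[\prod_{a\in A}\sigma^a\,\Big|\,u\Big].
\]

A \emph{clause} is a random positive function $W$ of some spins, called its \emph{legs}. Let each leg carry an independent copy of a trial. Different legs may carry different trials, in which case we insert empty steps to make the exponents agree. Let $\cF_l$ be generated by $W$ and by the steps up to $l$ of all legs, and define
\begin{equation}\label{e:rec}
\Phi_r=\log W,\qquad \Phi_{l-1}=\frac1{m_l}\log\E\big[e^{m_l\Phi_l}\,\big|\,\cF_{l-1}\big],\qquad \Psi(W)=\E\Phi_0 .
\end{equation}
We write $\Psi_\Gamma$ when all legs carry $\Gamma$. Let $\nu$ be the symmetric measure with $\nu(|x|>t)=C_0\beta^\alpha t^{-\alpha}$, and let $\{x_k\}$ and $\{x_k'\}$ be Poisson processes with intensities $\nu$ and $\nu/2$. The M\'ezard--Parisi functional is
\[
\cP(\Gamma)=\Psi_\Gamma(\Ws)-\Psi_\Gamma(\We),\qquad
\Ws=\sum_{\sigma_0=\pm1}e^{\sigma_0(h+\sum_kx_k\sigma_k)},\qquad \We=e^{\sum_kx_k'\sigma_k\sigma_k'} .
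\]
The recently proved M\'ezard--Parisi formula implies that $N^{-1}\E\log Z_N\to\inf\cP$; see Proposition~\ref{p:MP}. We call a sequence of trials \emph{minimizing} if $\cP(\Gamma_n)\to\inf\cP$.

\begin{theorem}\label{t:unique}
Let $\alpha,\beta,h,q,g_k$ be as in Theorem~\ref{t:main}. For every minimizing sequence $(\Gamma_n)$ and every set $A$ of even size,
\[
Q_A^{\Gamma_n}\longrightarrow g_{|A|}\big((q(u_{ab}))_{a<b,\ a,b\in A}\big)\qquad\text{in }L^2 .
\]
The same holds for every $A$ if $\Gamma_n$ is replaced by its image $\T\Gamma_n$ under the cavity map of Section~\ref{s:cavity}.
\end{theorem}

The functional $\cP$ depends on a trial only through its even multi-overlaps, so this is a complete uniqueness statement. It also shows that the limiting spin law is a weak limit of spin laws of trials. By \cite[Theorem 1.1]{PFdS}, that law therefore satisfies all the Franz--De Sanctis identities, and in particular the Ghirlanda--Guerra identities.

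The proofs use only that $\nu$ is symmetric, has full support, and integrates $\log\cosh x$, and that $\nu/N$ describes the couplings in the sense of \eqref{e:tail}. Both theorems therefore also hold for the Viana--Bray model with Gaussian couplings and $h\ne0$, at every connectivity and temperature. We do not determine for which parameters $q$ is constant. Our method also does not cover $h=0$, the case studied in \cite{JL}.

The proof has three parts. First, an interpolation that tolerates a small density of arbitrary clauses shows that the law of one Gibbs sample on a neighborhood in the graph of strong couplings converges, and that every minimizing sequence predicts the limit correctly. This concerns a single replica. The second part converts it into information about many replicas. Every finite weighted tree occurs approximately in the graph with positive density, and pendant vertices turn $h$ into any field we like. Certain of these trees act on the rest of the system by the factor $1+wX$, where $X$ is a prescribed arithmetic formula in the spins. This gives convergence of the expectations of an algebra of polynomials in the multi-overlaps, which is large enough to reconstruct a finite ultrametric space. Third, we show that a minimizing trial has no levels that the overlap cannot see. Such a level would move the magnetization at the root of one of our trees, and would then be visible in the overlap after all. Reproducibility can be read from the algebra, so it passes from the trials to the Gibbs measure.

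\subsection*{Previous work}
For Gaussian mixed $p$-spin models, Auffinger and Chen \cite{AC} proved that the Parisi measure is unique, using strict convexity of the Parisi functional. Aronow and Lopatto \cite{AL} recently identified the overlap array, up to signs, of unperturbed mixed even $p$-spin models. Theorems~\ref{t:unique} and~\ref{t:main} are counterparts of these results for an order parameter that involves all multi-overlaps. We do not use any convexity of $\cP$.

For diluted models, the upper bound on the free energy is due to Franz and Leone \cite{FL} and Panchenko and Talagrand \cite{PT}. A variational formula over spin distributions was found by Panchenko \cite{Pspin} and extended to the L\'evy model in \cite{CKS}. The M\'ezard--Parisi formula was proved in 2026 by OpenAI \cite{OAI} and by Panchenko \cite{PMP}. The latter paper, which builds on \cite{PRSB}, obtains approximate reproducibility after adding an extensive perturbation by which arbitrary clauses can be prescribed. Our trees play a similar role, but they are already present in the model. Panchenko \cite{PFdS} then showed that the Franz--De Sanctis identities, which a small perturbation enforces, characterize the limits of trials. He points out that these identities cannot force the overlap to reveal the whole tree. These structural results concern subsequential limits of perturbed models, and do not say whether the limit is unique.

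We use the formula of \cite{OAI} as an input. We also borrow the interpolation of \cite{FL,PT}, the idea from \cite{Pdiff} that a convex infimum of smooth functions is differentiable, and Kelly's counting argument for reconstructing disconnected graphs \cite{Kelly}.

\subsection*{Outline}
Section~\ref{s:clauses} shows that minimizing trials nearly solve the cavity equation. In Section~\ref{s:reduction} we deduce both theorems from two propositions. The first is proved in Section~\ref{s:interpolation} and the second in Section~\ref{s:repro}.

\subsection*{Notation}
We write $[k]=\{1,\dots,k\}$. For a spin $\sigma_v$ we write $\xi_v=(1+\sigma_v)/2\in\{0,1\}$. Constants $C$ may change from line to line. They never depend on $N$ or on a trial. We often use the following fact. If a sequence of power series with $k$-th coefficients bounded by $C^k$ converges pointwise on a small interval $(0,w_0)$, then each coefficient converges, and the limit on the interval determines the limits of the coefficients.

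\section{Clauses and the Cavity Map}\label{s:clauses}

\subsection{Comparison of sites}
A \emph{state} is a random probability measure $\la\cdot\ra$. We evaluate a clause in a state by attaching each leg to an independent \emph{fresh site}. For a Gibbs measure, a fresh site is a uniformly random coordinate. For a Ruelle cascade, a fresh site of kind $\Gamma$ is a copy of the process $Y$ generated along the tree of the cascade. In the latter case, $\la\cdot\ra$ averages over the leaves and over the steps of exponent $1$, and $\Psi(W)=\E\log\la W\ra$ \cite[Chapter 2]{Pbook}. In both cases, given the replicas, the law of their spins at a fresh site has the multi-overlaps as its Fourier coefficients.

Suppose that $\tau_e$ are functions with values $\pm1$, and that the couplings $x_e$ have fair signs, independent of each other and of everything else. Jensen's inequality gives
\begin{equation}\label{e:jensen}
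0\le\E\log\big\la e^{\sum_ex_e\tau_e}\big\ra\le\E\sum_e\log\cosh x_e .
\end{equation}
For each $\eta>0$ and all large $N$, the couplings in \eqref{e:H} satisfy
\begin{equation}\label{e:tail}
\P(x_{12}\in\cdot\,)=\frac{\nu}{N}\ \text{ on }\{|x|>\eta\},\qquad
\limsup_{N\to\infty}N\,\E\big[x_{12}^2;\,|x_{12}|\le\eta\big]\le\int_{|x|\le\eta}x^2\,d\nu .
\end{equation}
Also $\int\log\cosh x\,d\nu<\infty$, because $\alpha\in(1,2)$. By \eqref{e:jensen}, dropping the couplings with $|x|\le\eta$ changes each expected logarithm below by an amount per vertex that vanishes with $\eta$, uniformly over states. This justifies differentiating in the intensity of a Poisson process of infinite mass. The series in $\Ws$ and $\We$ converge almost surely and have all exponential moments given $\cF_0$, so \eqref{e:rec} makes sense for them.

For an edge between fresh sites with multi-overlaps $Q$ and $Q'$, averaging over the sign and expanding the logarithm gives
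\begin{equation}\label{e:edge}
\int\E\log\la e^{x\sigma\sigma'}\ra\,\nu(dx)=\sum_{k\ge1}c_k\big(1-\E\la Q_{[2k]}Q'_{[2k]}\ra\big),\qquad c_k=\frac1{2k}\int\tanh^{2k}x\,d\nu .
\end{equation}
Here $c_k>0$ and $\sum_kc_k=\int\log\cosh x\,d\nu<\infty$. We measure the distance between two kinds of sites by
\[
d^2=\sum_{k\ge1}2^{-k}\,\E\big\la(Q_{[k]}-Q'_{[k]})^2\big\ra ,
\]
and let $\dev^2$ be the same sum over even $k$. For two trials, $d(\Gamma,\Gamma')$ and $\dev(\Gamma,\Gamma')$ refer to the cascade, so they are $L^2$ distances between functions of $u$.

Call a clause \emph{tame} if it can be approximated, in the value of $\E\log\la W\ra$ and uniformly over states and kinds of sites, by clauses with deterministic bounds on the number of legs and on $|\log W|$. Every clause in this paper is tame. Indeed, once the small couplings are dropped it has finitely many legs and $\E\|\log W\|_\infty<\infty$, and we may then replace it by $1$ on an event of small probability. Call a leg \emph{symmetric} if its spin enters $W$ multiplied by its own independent fair sign. The approximation just described preserves this property.

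\begin{lemma}\label{l:compare}
Let $W$ be tame. There is a bounded function $\omega$ with $\omega(0+)=0$, depending only on the law of $W$, such that in any state, switching some legs from sites of one kind to sites of another changes $\E\log\la W\ra$ by at most $\omega(d)$. If the switched legs are symmetric, the change is at most $\omega(\dev)$.
\end{lemma}

\begin{proof}
We may assume that there are at most $p$ legs and that $|\log W|\le L$. Then
\[
\log\la W\ra=L-\sum_{k\ge1}\frac1k\Big\la\prod_{a\le k}\big(1-e^{-L}W(\sigma^a)\big)\Big\ra .
\]
Given $k$ replicas, the columns of spins at different legs are independent. The laws of a column under the two kinds differ in total variation by at most $\sum_{A\subset[k]}|Q_A-Q_A'|$. So the switch changes the expectation of the $k$-th term by at most
\[
p\,(1-e^{-2L})^k\min\Big(1,\sum_{A\subset[k]}\E\la|Q_A-Q'_A|\ra\Big).
\]
Summing over $k$ proves the first claim. A fair sign removes the Fourier coefficients with $|A|$ odd, which proves the second.
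\end{proof}

\subsection{The cavity map}\label{s:cavity}
A clause is \emph{rooted} if it is written as $W=\sum_{\sigma_0}W(\sigma_0)$, with positive terms. Given trials on its legs, we define a new trial, the \emph{output} of $W$. Its initial variable consists of $W$ and the initial variables of the legs. Its $l$-th step consists of the $l$-th steps of the legs, with their conditional law reweighted by $e^{m_l(\Phi_l-\Phi_{l-1})}$. In the last step we also draw its spin $\sigma_0$, with probability $W(\sigma_0)/W$. The \emph{cavity map} sends $\Gamma$ to the output $\T\Gamma$ of $\Ws$ with legs carrying $\Gamma$.

Let $U$ be an independent clause, one of whose legs is $\sigma_0$. Then
\begin{equation}\label{e:absorb}
\Psi\Big(\sum_{\sigma_0}W(\sigma_0)U(\sigma_0,\cdot)\Big)=\Psi(W)+\Psi(U),
\end{equation}
where on the right the leg $\sigma_0$ of $U$ carries the output of $W$. Indeed, the sum of the solutions of the two recursions on the right solves the recursion on the left. We call this \emph{absorbing} $W$. In the same way, $\Psi$ is additive over independent clauses with disjoint legs.

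For $|t|<1$ and a trial $\Lambda$, let $\Psi(W;t,\Lambda)$ be the left side of \eqref{e:absorb} with $U=1+t\sigma_0\sigma'$, where $\sigma'$ carries $\Lambda$.

\begin{lemma}\label{l:output}
Let $\Sigma_n$ and $\Sigma_n'$ be the outputs of rooted clauses $W_n$ and $W_n'$. Suppose that there are constants $b_n$ such that $\sup_\Lambda|\Psi(W_n;t,\Lambda)-\Psi(W_n';t,\Lambda)-b_n|\to0$ for each $t$. Then $d(\Sigma_n,\Sigma_n')\to0$.

In particular, if $\dev(\Gamma_n,\Gamma_n')\to0$, then the output of $\Ws$ with $\Gamma_n'$ on the legs with $|x|>\eta$ and $\Gamma_n$ on the others is at distance $o(1)$ from $\T\Gamma_n$, for each $\eta\ge0$.
\end{lemma}

\begin{proof}
By \eqref{e:absorb},
\[
\Psi(W_n;t,\Lambda)=\Psi(W_n)-\sum_{k\ge1}\frac{(-t)^k}k\,\E\big[Q^{\Sigma_n}_{[k]}Q^\Lambda_{[k]}\big],
\]
and similarly for $W_n'$. Taking $\Lambda=\Sigma_n$ and $\Lambda=\Sigma_n'$ and comparing coefficients gives the first claim. The second follows from Lemma~\ref{l:compare}, since the legs of $\Ws$ are symmetric.
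\end{proof}

\begin{lemma}\label{l:fixed}
If $(\Gamma_n)$ is minimizing, then $\dev(\Gamma_n,\T\Gamma_n)\to0$.
\end{lemma}

\begin{proof}
For a trial $\Gamma$, let $\Gamma^s$ be the trial that follows $\T\Gamma$ with probability $s$ and $\Gamma$ otherwise, the choice being part of $Y_0$. Its multi-overlaps are affine in $s$. In $\Ws$, legs of the two kinds arrive with intensities $s\nu$ and $(1-s)\nu$. Differentiating in these intensities and using \eqref{e:absorb} and \eqref{e:edge}, we get
\[
\frac{d}{ds}\cP(\Gamma^s)=-\sum_kc_k\,\E\Big[\big(Q^{\T(\Gamma^s)}_{[2k]}-Q^{\Gamma^s}_{[2k]}\big)\big(Q^{\T\Gamma}_{[2k]}-Q^{\Gamma}_{[2k]}\big)\Big].
\]
We have $d(\Gamma^s,\Gamma)\le2s$. By Lemma~\ref{l:output}, the derivative therefore converges as $s\to0$, uniformly in $\Gamma$, to $-\sum_kc_k\E(Q^{\T\Gamma}_{[2k]}-Q^\Gamma_{[2k]})^2$. If this quantity stayed away from zero along a subsequence of $(\Gamma_n)$, a fixed small $s$ would lower $\cP(\Gamma_n)$ by a fixed amount. That is impossible.
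\end{proof}

Finally, we state the form of the M\'ezard--Parisi formula that we need. Consider $N$ spins in a field $h$, with a Poisson process of couplings of intensity $\mu/N$ on each pair, where $\mu$ is a finite symmetric measure with finite first moment. This is the Viana--Bray model. By \cite{OAI}, its free energy converges to the infimum of $\cP$, with $\mu$ in place of $\nu$, over all trials of finite depth.

\begin{proposition}\label{p:MP}
We have $N^{-1}\E\log Z_N\to\inf\cP$. The same holds if each pair carries a Poisson process of couplings of intensity $\nu/N$.
\end{proposition}

\begin{proof}
Drop the couplings with $|x|\le\eta$. By \eqref{e:jensen} and \eqref{e:tail}, this changes both free energies, and $\cP(\Gamma)$ uniformly in $\Gamma$, by an amount that vanishes with $\eta$. The two truncated models can be coupled so that the expected number and total size of the couplings on which they differ are $O(1)$. Apply the cited formula and let $\eta\to0$.
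\end{proof}

\section{Reduction to Trials}\label{s:reduction}

For the rest of the paper, we fix a minimizing sequence $(\Gamma_n)$. In this section we state two propositions about it and use them to prove the main theorems.

Given $\eta>0$, call a coupling \emph{strong} if $|x|>\eta$ and \emph{weak} otherwise, and let $\lambda=\nu(|x|>\eta)$. Given $\rho\ge0$, let $\ball_i$ be the rooted graph formed by the strong paths of length at most $\rho$ starting at $i$, marked with its couplings and spins.

Let $T_\rho$ be the Galton--Watson tree of depth $\rho$ in which the couplings from a vertex to its children form a Poisson process with intensity $\nu$ restricted to the strong values. Give every vertex of $T_\rho$ a Poisson process of weak legs, and give the vertices at depth $\rho$ a Poisson process of strong legs as well, with intensities the restrictions of $\nu$. For a bounded measurable function $\psi$ of rooted marked graphs, define the clause
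\begin{equation}\label{e:tree}
W_{\rho,\eps}=\sum_{(\sigma_v)_{v\in T_\rho}}\exp\Big(h\sum_v\sigma_v+\sum_{\text{edges and legs }vv'}x_{vv'}\sigma_v\sigma_{v'}+\eps\psi(T_\rho,\sigma)\Big).
\end{equation}
Its legs are symmetric. The prediction of a trial for $\psi$ is $a_\Gamma(\psi)=\partial_\eps\Psi_\Gamma(W_{\rho,\eps})|_{\eps=0}$. This is the average of $\psi$ in the cascade tilted by the tree. Let $\Gamma^{(\rho)}$ be the output of $W_{\rho,0}$, rooted at the root of $T_\rho$, with legs carrying $\Gamma$. Set $\tau=\E|T_\rho|=1+\lambda+\dots+\lambda^\rho$.

\begin{lemma}\label{l:peel}
For all $\eta$ and $\rho$, we have $d(\Gamma_n^{(\rho)},\T\Gamma_n)\to0$ and $\Psi_{\Gamma_n}(W_{\rho,0})-\tau\Psi_{\Gamma_n}(\Ws)\to0$.
\end{lemma}

\begin{proof}
For $\rho=0$ both quantities vanish. For $\rho\ge1$, absorb the subtrees of the children of the root. This adds $\lambda\Psi_{\Gamma_n}(W_{\rho-1,0})$ and leaves $\Ws$, with $\Gamma_n^{(\rho-1)}$ on its strong legs and $\Gamma_n$ on its weak legs. By induction and Lemma~\ref{l:fixed}, $\dev(\Gamma_n^{(\rho-1)},\Gamma_n)\to0$. Now apply Lemmas~\ref{l:compare} and~\ref{l:output}.
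\end{proof}

The first proposition concerns a single replica.

\begin{proposition}\label{p:local}
Fix $\eta$, $\rho$, $\psi$, and an integer $k\ge0$. Consider the model on $N+k$ spins whose couplings have the same law as in \eqref{e:H}. Then $\E\la\psi(\ball_1)\ra$ as $N\to\infty$ and $a_{\Gamma_n}(\psi)$ as $n\to\infty$ converge to the same limit.
\end{proposition}

The second concerns only the trials.

\begin{proposition}\label{p:repro}
Let $h\ne0$. Along a subsequence, $Q^{\T\Gamma_n}_{\{1,2\}}$ converges in $L^2$ to $q(u_{12})$ for a nondecreasing $q$, and every $Q_A^{\T\Gamma_n}$ converges in $L^2$ to a function of $(q(u_{ab}))_{a,b\in A}$.
\end{proposition}

\subsection{Circuits}\label{s:circuits}
From now on $h\ne0$. A \emph{circuit} is a finite rooted tree $F$ with a nonzero coupling $x_{vv'}$ on each edge and a field $y_v\in\R$ at each vertex. Each vertex is either \emph{public} or \emph{private}. The root is private, and no two public vertices are adjacent. The circuit defines a rooted clause whose legs are the public spins:
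\[
W_F=\sum_{\text{private spins}}\exp\Big(\sum_{vv'}x_{vv'}\sigma_v\sigma_{v'}+\sum_vy_v\sigma_v\Big).
\]

A private pendant vertex with field $h$, attached to $v$ by a coupling $x$, contributes the factor $2\cosh(h+x\sigma_v)$. Up to a constant, this is a field $\operatorname{artanh}(\tanh h\tanh x)$ at $v$. These fields fill the interval $(-|h|,|h|)$, and every real number is a finite sum of them. After adding pendant vertices, we may therefore assume that $y_v=h$ at private vertices and $y_v=0$ at public ones. This is the only place where we use $h\ne0$.

We next locate $F$ in the model. Let $k$ be the number of private vertices, and let $\rho$ exceed the depth of $F$ by one. For small $\theta>0$, take $\eta=\theta$, and let $I_e$ be the interval of length $\theta$ centered at the coupling of the edge $e$. An \emph{occurrence} of $F$ in a rooted graph of strong couplings is an injective root-preserving embedding such that the coupling on each edge $e$ lies in $I_e$, and the images of the private vertices have no other strong edges. Let $\cN$ be the number of occurrences in $T_\rho$. It has finite moments, and the Mecke formula for Poisson processes gives
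\[
\E\cN=c_\theta:=e^{-k\lambda}\prod_e\nu(I_e)>0 .
\]
The same formula describes the law of the tree biased by $\cN$, with a uniformly chosen occurrence marked. It consists of $F$, with couplings sampled from the intervals $I_e$, with weak legs at the private vertices, and with an independent copy of $T_{\rho-j}$ and its legs grafted at each public vertex of depth $j$. After absorbing the grafted trees, we reach the following description.
\begin{quote}
$(\ast)$ Under the biased law, $W_{\rho,0}$ becomes $W_F$ with three modifications. Each coupling is moved by at most $\theta$. Each private vertex has weak legs. Each public vertex carries one of the trials $\Gamma_n^{(j)}$, $j\le\rho$.
\end{quote}

\begin{lemma}\label{l:circuit}
For every circuit $F$ and every function $\varphi$ of its public spins, the quantity
\[
\E\big[\la\varphi W_F\ra/\la W_F\ra\big]
\]
has the same limit for the Gibbs measure of \eqref{e:H}, as $N\to\infty$, and for the cascade with sites of kind $\T\Gamma_n$, as $n\to\infty$.
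\end{lemma}

\begin{proof}
Let $\psi$ be the sum, over the occurrences of $F$, of $\varphi$ evaluated at the images of the public vertices. This is a function of the ball of radius $\rho$. Its second moments are bounded uniformly in $N$, so Proposition~\ref{p:local} applies to it by truncation. We use that proposition with $N+k$ spins.

Fix a labeled copy of $F$ rooted at vertex $1$, and condition on its being an occurrence. The number of such copies times the probability of this event tends to $c_\theta$, by \eqref{e:tail}. Under the conditioning, the $N$ spins outside the private vertices have exactly the couplings of \eqref{e:H} among themselves. The private vertices interact with them through the edges of $F$ and through weak couplings with independent fair signs.

Let $V$ be the contribution to the Hamiltonian of the weak couplings at the private vertices. In any state,
\[
\big\la\,|e^V/\la e^V\ra-1|\,\big\ra\le2\la|e^V-1|\ra .
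\]
For each configuration, $\E(e^V-1)^2\le\E e^{2V}-1$. By \eqref{e:tail}, the upper limit of the right side as $N\to\infty$ vanishes with $\theta$. So we may drop $V$, and then move the couplings of $F$ to the centers of their intervals. We conclude that $c_\theta^{-1}\E\la\psi(\ball_1)\ra$ differs from the first quantity in the lemma by an error whose upper limit vanishes with $\theta$. Here distinct public sites and independent uniform ones give the same result up to $O(1/N)$.

By $(\ast)$ and the same estimates, $c_\theta^{-1}a_{\Gamma_n}(\psi)$ is within $o_\theta(1)$ of $\E[\la\varphi W_F\ra/\la W_F\ra]$ for the cascade with public sites of kinds $\Gamma_n^{(j)}$, uniformly in $n$. This expression is the derivative at $\eps=0$ of $\Psi(W_Fe^{\eps\varphi})$, whose second derivative is bounded. By Lemmas~\ref{l:compare} and~\ref{l:peel}, we may replace each $\Gamma_n^{(j)}$ by $\T\Gamma_n$ at a cost $o(1)$. Letting $\theta\to0$ completes the proof.
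\end{proof}

\subsection{Formulas}
Define \emph{formulas} recursively as finite products
\[
X=\prod_c(1+z_cX_c),\qquad z_c>0,
\]
where each $X_c$ is either the variable $\xi_j$ of a site or a formula, and no site is used twice. The empty product is allowed.

\begin{lemma}\label{l:gate}
For every formula $X$ and every $w>0$, there is a sequence of circuits with root $v$ such that, after multiplication by constants, $W_F(\xi_v=0)\to1$ and $W_F(\xi_v=1)\to wX$.
\end{lemma}

\begin{proof}
On a tree, any weight of the form $\prod_vw_v^{\xi_v}\prod_{vv'}(1+z_{vv'}\xi_v\xi_{v'})$ with positive parameters is an Ising weight, up to a constant. Give the root the parameter $w_v=w$. If $X_c=\xi_j$, attach $j$ as a public vertex with $w_j=1$ and $z_{vj}=z_c$. It contributes $1$ when $\xi_v=0$ and $1+z_c\xi_j$ when $\xi_v=1$.

If $X_c$ is a formula, take $\eps>0$. By induction there is a circuit whose two weights are $1$ and $\eps X_c$, up to arbitrarily small relative errors. Attach its root to $v$ with the parameter $z_c/\eps$. Up to these errors, it contributes $1+\eps X_c$ when $\xi_v=0$ and $1+(\eps+z_c)X_c$ when $\xi_v=1$. Let $\eps\to0$.
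\end{proof}

For a formula $X$ and a set $A$ of replicas, let $f^X_A$ be the average of $\prod_{a\in A}X(\sigma^a)$ over the fresh sites, with $f_\emptyset^X=1$. Define $f_A^{\xi}$ in the same way for a single site. Since no site is used twice,
\begin{equation}\label{e:poly}
f^X_A=\prod_c\sum_{B\subset A}z_c^{|B|}f_B^{X_c},\qquad f_A^\xi=2^{-|A|}\sum_{B\subset A}R_B ,
\end{equation}
where $R_\emptyset=1$. So $f^X_A$ is a polynomial in the multi-overlaps $(R_B)_{B\subset A}$. Let $\cV_k$ be the linear span of the polynomials $f^X_{[k]}$. For $f\in\cV_j$ and $|B|=j$, we write $f_B$ for the value of $f$ on the replicas in $B$.

\begin{lemma}\label{l:algebra}
The following statements hold.
\begin{enumerate}
\item[(i)] The space $\cV_k$ is an algebra that contains $1$ and $R_{[k]}$.
\item[(ii)] If $f\in\cV_j$ and $j\le k$, then $\sum_{B\subset[k],\,|B|=j}f_B\in\cV_k$.
\item[(iii)] For $f\in\cV_k$, the expectations $\E\la f(R)\ra$ and $\E f(Q^{\T\Gamma_n})$ converge to the same limit.
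\end{enumerate}
\end{lemma}

\begin{proof}
The product of two formulas on disjoint sites is a formula, so $\cV_k$ is an algebra. Extracting the coefficient of $z^j$ in $f_{[k]}^{1+zX}$ gives (ii). The same extraction from $f_{[k]}^{1+z\xi}$ shows that $\sum_{|B|=j}f_B^\xi\in\cV_k$. Since $\sigma=2\xi-1$, the multi-overlap $R_{[k]}$ is a linear combination of these sums. This proves (i).

The conclusion of Lemma~\ref{l:circuit} passes to limits of clauses with a positive limit. By Lemma~\ref{l:gate}, it holds for the clause $1+wX$. With $\varphi=(1+wX)^{-1}$ and small $w>0$, it concerns the quantity
\[
\E\frac1{1+w\la X\ra}=\sum_{k\ge0}(-w)^k\,\E\big\la f^X_{[k]}\big\ra .
\]
Comparing coefficients gives (iii).
\end{proof}

We call an array $(R_B)_B$ with entries in $[-1,1]$ \emph{ultrametric} if its pairwise entries are. The \emph{shape} of its restriction to $A$ is the matrix of pairwise entries on $A$, up to relabeling.

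\begin{lemma}\label{l:kelly}
On ultrametric arrays, the values of the functions in $\cV_k$ determine the shape on $[k]$.
\end{lemma}

\begin{proof}
We use induction on $k$. For $k\le2$ the claim follows from Lemma~\ref{l:algebra}(i). Let $k\ge3$ and $j<k$. Since $\cV_j$ is an algebra, Lemma~\ref{l:algebra}(ii) shows that the values of $\cV_k$ determine the multiset of vectors $(f_B)_{f\in\cV_j}$, as $B$ ranges over the subsets of size $j$. By induction, they determine how many proper subsets have each shape. In particular, they determine the smallest pairwise entry $q_*$.

By ultrametricity, $[k]$ splits into at least two blocks, such that the entries within a block exceed $q_*$ and the entries between blocks equal $q_*$. Let $K$ be a shape with all entries larger than $q_*$. Every subset of shape $K$ lies inside a block. The number of such subsets is therefore the number of blocks of shape $K$, plus the number of copies of $K$ inside larger blocks. By downward induction on the size of $K$, we recover the number of blocks of each shape. This determines the shape on $[k]$.
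\end{proof}

\subsection{Proof of Theorems~\ref{t:main} and~\ref{t:unique}}
Let $Q$ be a limiting array given by Proposition~\ref{p:repro}. It is exchangeable and ultrametric, and
\begin{equation}\label{e:rep}
Q_A=g_{|A|}\big((Q_{\{a,b\}})_{a<b,\ a,b\in A}\big)\quad\text{almost surely}
\end{equation}
for some measurable functions $g_k$. By exchangeability, we may take $g_k$ to depend only on the shape.

Let $R$ be any subsequential limit in law of the multi-overlaps of the Gibbs measure. By Lemma~\ref{l:algebra}, the bounded families $(f(R))_{f\in\cV_k}$ and $(f(Q))_{f\in\cV_k}$ have the same joint moments, and hence the same law.

The space $\cV_3$ contains all power sums of the three pairwise overlaps. So the multiset of these overlaps has the same law for $R$ as for $Q$. Ultrametricity says that the two smallest of them agree, and therefore $R$ is ultrametric. By Lemma~\ref{l:kelly}, the pair consisting of the shape on $[k]$ and $R_{[k]}$ is a function of the values of $\cV_k$. This function is continuous, because the ultrametric arrays form a compact set. The pair thus has the same law for $R$ as for $Q$. It follows that $R$ satisfies \eqref{e:rep} with the same functions $g_k$. The law of an exchangeable matrix is determined by the law of its shape, so $R$ and $Q$ have the same law. This proves Theorem~\ref{t:main}.

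The argument applies to every subsequence of every minimizing sequence. Each limit from Proposition~\ref{p:repro} therefore has the law found in Theorem~\ref{t:main}. That law determines $q$ almost everywhere, as the quantile function of the overlap, and it determines the functions $g_k$ almost surely. Hence $Q_A^{\T\Gamma_n}$ converges in $L^2$ along the whole sequence, to the stated limit. Together with Lemma~\ref{l:fixed}, this proves Theorem~\ref{t:unique}. \qed

\section{Interpolation}\label{s:interpolation}

We now prove Proposition~\ref{p:local}. We may assume that $|\psi|\le1$. We write $N$ for the total number of spins. The shift by $k$ multiplies the intensities by $1+O(1/N)$, which affects none of the estimates below. Constants may depend on $\eta$ and $\rho$. For $|\eps|\le1$ and $0<\delta<1/(2\tau)$, set
\[
F_N(\eps)=\E\log\sum_\sigma\exp\Big(H(\sigma)+\eps\sum_{i\le\delta N}\psi(\ball_i)\Big).
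\]

The perturbation involves only a small part of the graph, which we cut out and regard as a collection of clauses. Let $M=\lfloor(1-\delta\tau)N\rfloor$. Consider $M$ spins in the field $h$, with a Poisson process of couplings of intensity $\nu/N$ on each pair. Add a Poisson number, with mean $\delta N$, of independent copies of $W_{\rho,\eps}$, with legs at uniformly random spins. Let $\widetilde F_N(\eps)$ be the expected logarithm of the partition function.

\begin{lemma}\label{l:cut}
We have $|F_N(\eps)-\widetilde F_N(\eps)|\le C\delta^2N+o(N)$.
\end{lemma}

\begin{proof}
Throughout, we bound the cost of changing weak couplings by \eqref{e:jensen}, and the cost of changing a strong coupling by its absolute value. The perturbation does not depend on the weak couplings. As in Proposition~\ref{p:MP}, we first replace the couplings on each pair by a Poisson process of intensity $\nu/N$. A given ball changes with probability $o(1)$, so the total cost is $o(N)$.

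Take $\lfloor\delta N\rfloor$ independent copies of $T_\rho$. Label their roots $1,2,\dots$, and give the other vertices independent uniform labels in $[N]$. Go through the vertices in breadth-first order, and discard a vertex and its descendants whenever its label belongs to a vertex already kept. What is kept has the law of a breadth-first spanning forest of the union $\cB$ of the balls $\ball_i$, $i\le\delta N$, and we identify the two. The trees have finite moments. Hence $\E|\cB|^2\le C\delta^2N^2+CN$, and the expected number of discarded vertices is at most $C\delta^2N+C$.

Given the forest, three families of edges are still independent Poisson processes of intensity $\nu/N$ per pair. These are the edges outside $\cB$, the weak edges leaving $\cB$, and the strong edges leaving $\cB$ from depth $\rho$. No other edges leave $\cB$. The additional edges inside $\cB$ are dominated by a Poisson process of the same intensity. We now make the following changes.
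\begin{enumerate}
\item Restore the discarded vertices as new spins, with their tree edges and with legs to the complement of $\cB$. Each costs $O(1)$ in expectation.
\item Replace each $\psi(\ball_i)$ by the value of $\psi$ on the $i$-th tree. The two agree unless a label of that tree is repeated, or an additional strong edge inside $\cB$ meets it. This has probability at most $C\delta+o(1)$.
\item Delete the additional edges inside $\cB$, and raise the total intensity of the legs at each vertex from $(1-|\cB|/N)\nu$ to $\nu$, restricted to the weak values where appropriate. The cost is at most $C\E|\cB|^2/N$.
\item Change the number of spins outside the trees from $N-|\cB|$ to $M$, resampling the legs that are affected. Each spin costs $O(1)$, and $\E|N-|\cB|-M|\le C\delta^2N+o(N)$. The event $|\cB|>3N/4$ contributes $o(N)$.
\item Replace the number of trees by a Poisson variable of mean $\delta N$, at a cost $O(\sqrt N)$.
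\end{enumerate}
Summing over the spins of each tree now gives the model that defines $\widetilde F_N$.
\end{proof}

The clauses $W_{\rho,\eps}$ need not have the convexity that the usual interpolation bound requires. The next lemma shows that this costs only $o(\delta)$.

\begin{lemma}\label{l:interpolate}
Fix $\eps$. For every trial $\Gamma$,
\[
\limsup_{N\to\infty}\frac{\widetilde F_N(\eps)}N\le\cP(\Gamma)+\delta\big(\Psi_\Gamma(W_{\rho,\eps})-\tau\Psi_\Gamma(\Ws)\big)+o(\delta),
\]
where the error is uniform in $\Gamma$.
\end{lemma}

\begin{proof}
Start with the product of the cascade of $\Gamma$ and the measure $e^{h\sum_i\sigma_i}$ on $\{-1,1\}^M$. For $s\in[0,1]$, multiply it by independent Poisson families of factors with the following intensities.
\[
\begin{array}{ll}
\text{edges between two uniform spins}& s(1-\delta\tau)M\nu/2\\
\text{edges between a uniform spin and a fresh trial site}\quad& (1-s)M\nu\\
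\text{edges between two fresh trial sites}& s(1+\delta\tau)M\nu/2\\
\text{copies of $W_{\rho,\eps}$ with legs at uniform spins}& s\delta N\\
\text{copies of $W_{\rho,\eps}$ with legs at fresh trial sites}& (1-s)\delta N
\end{array}
\]
Let $\phi(s)$ be the expected logarithm of the total mass, and let $\la\cdot\ra_s$ be the normalized measure. By additivity of $\Psi$,
\[
\phi(0)=M\Psi_\Gamma(\Ws)+\delta N\Psi_\Gamma(W_{\rho,\eps}),\qquad
\phi(1)=\widetilde F_N(\eps)+(1+\delta\tau)M\Psi_\Gamma(\We)+O(1).
\]
Write $R$ for the multi-overlaps of the $M$ spins and $Q$ for those of the trial. By \eqref{e:edge},
\[
\frac{\phi'(s)}M=-D+\frac{\delta\tau}2\sum_kc_k\,\E\big\la R_{[2k]}^2-Q_{[2k]}^2\big\ra_s+\frac{\delta N}M\Delta,
\qquad D=\frac12\sum_kc_k\,\E\big\la(R_{[2k]}-Q_{[2k]})^2\big\ra_s .
\]
Here $\Delta$ is the difference between the values of $\E\log\la W_{\rho,\eps}\ra_s$ for the two kinds of legs.

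The second term is at most $C\delta\sqrt D$. Since every $c_k$ is positive, the distance $\dev$ between the two kinds of sites in the state $\la\cdot\ra_s$ tends to zero with $D$. The legs of $W_{\rho,\eps}$ are symmetric, so Lemma~\ref{l:compare} bounds $\Delta$ in terms of $\dev$. Thus
\[
\phi'(s)/M\le-D+\delta\,\omega(D)
\]
for a bounded nondecreasing function $\omega$ with $\omega(0+)=0$, which does not depend on $N$, $s$, $\delta$, or $\Gamma$. The right side is negative unless $D\le\delta\sup\omega$, so it is at most $\delta\,\omega(\delta\sup\omega)=o(\delta)$. Integrating over $s$ gives
\[
\limsup_{N\to\infty}\frac{\widetilde F_N(\eps)}N\le(1-\delta\tau)\Psi_\Gamma(\Ws)-(1-\delta^2\tau^2)\Psi_\Gamma(\We)+\delta\Psi_\Gamma(W_{\rho,\eps})+o(\delta).
\]
Since $0\le\Psi_\Gamma(\We)\le\sum_kc_k$, this is the claim.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:local}]
By convexity and the symmetry between the spins,
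\[
F_N(\eps)-F_N(0)\ge\eps\lfloor\delta N\rfloor\,\E\la\psi(\ball_1)\ra .
\]
By Proposition~\ref{p:MP}, $F_N(0)/N\to\inf\cP$. The second derivative of $\Psi_\Gamma(W_{\rho,\eps})$ in $\eps$ is an expected variance of $\psi$, so
\[
\Psi_\Gamma(W_{\rho,\eps})\le\Psi_\Gamma(W_{\rho,0})+\eps a_\Gamma(\psi)+\eps^2/2 .
\]
We combine these facts with Lemmas~\ref{l:cut} and~\ref{l:interpolate}, applied with $\eps>0$ and with $-\eps$. The result is
\[
\limsup_{N\to\infty}\big|\E\la\psi(\ball_1)\ra-a_\Gamma(\psi)\big|
\le\frac\eps2+\frac1\eps\Big(\frac{\cP(\Gamma)-\inf\cP}\delta+\big|\Psi_\Gamma(W_{\rho,0})-\tau\Psi_\Gamma(\Ws)\big|+o_\delta(1)\Big).
\]
Take $\Gamma=\Gamma_n$ and let $n\to\infty$, using Lemma~\ref{l:peel}. Then let $\delta\to0$, and finally $\eps\to0$. We find that the left side tends to zero as $n\to\infty$. Both sequences are therefore Cauchy, and they have the same limit.
\end{proof}

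\section{Reproducibility}\label{s:repro}

It remains to prove Proposition~\ref{p:repro}. Write $\Sigma_n=\T\Gamma_n$. For $t\in[0,1)$, let $\cF_t$ and $\Phi_t$ now denote the objects in \eqref{e:rec} at the last step whose exponent is at most $t$. The overlap of a trial at height $t$ is $\E(\E[\sigma\,|\,\cF_t])^2$. It is nondecreasing in $t$, and its increments are the mean squared increments of the martingale $\E[\sigma\,|\,\cF_t]$.

By Helly's theorem, we may pass to a subsequence along which the overlap of $\Sigma_n$ converges in $L^2[0,1]$ to a nondecreasing function $q$. A \emph{flat interval} is a maximal open interval on which $q$ is constant. We must show that the multi-overlaps do not distinguish between heights in the same flat interval.

We will use the following property of \eqref{e:rec}. If the terminal value is bounded by $L$, then so is every $\Phi_l$, and summation by parts gives
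\begin{equation}\label{e:density}
e^{-2L}\le\prod_{i<l\le j}e^{m_l(\Phi_l-\Phi_{l-1})}\le e^{2L}.
\end{equation}
The derivative of $\Phi_i$ with respect to $\Phi_j$ is the conditional expectation weighted by this product. So the map $\Phi_j\mapsto\Phi_i$ is $e^{2L}$-Lipschitz in $L^1$ on functions bounded by $L$.

\subsection{Flat intervals}
Let $X=(1+\xi)(1+\xi')$, where the two legs carry $\Sigma_n$. For $0<w\le1$, let $\Phi^w_t$ solve the recursion for the clause $1+wX$.

\begin{lemma}\label{l:flat}
If $t_1<t_2$ lie in the same flat interval $I$, then $\E|\Phi^w_{t_2}-\Phi^w_{t_1}|\to0$ as $n\to\infty$.
\end{lemma}

\begin{proof}
Up to a constant factor, $1+wX=\sum_{\xi_v}(wX)^{\xi_v}$ is the clause of a circuit $F$ with root $v$. Let $\Sigma_n^w$ be its output, and let $q_n^w$ be the overlap of this output. We first show that
\begin{equation}\label{e:flat}
q_n^w(t_2)-q_n^w(t_1)\to0 .
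\end{equation}

Fix $\theta>0$ and use the notation of Section~\ref{s:circuits}. By Lemma~\ref{l:peel}, the overlap of $\Gamma_n^{(\rho)}$ converges to $q$ in $L^2$. It is monotone, so its increment over any compact subinterval of $I$ tends to zero. This increment equals $\E Z_n$, where $Z_n\in[0,1]$ is the mean squared increment of the root martingale conditioned on the tree $T_\rho$.

Let $\Sigma_{n,\theta}$ be the output of $W_{\rho,0}$ when the law of the tree is biased by $\cN$. The corresponding increment for $\Sigma_{n,\theta}$ is
\[
c_\theta^{-1}\E[\cN Z_n]\le c_\theta^{-1}(\E\cN^2)^{1/2}(\E Z_n)^{1/2}\to0 .
\]
Now consider the three modifications in $(\ast)$. The first two change $\Psi(W_F;t,\Lambda)$ by $o_\theta(1)$, uniformly in $n$ and $\Lambda$, by \eqref{e:jensen}. The third changes it by $o(1)$ as $n\to\infty$, uniformly in $\Lambda$, by Lemmas~\ref{l:compare} and~\ref{l:peel}. Lemma~\ref{l:output} then gives
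\[
\lim_{\theta\to0}\limsup_{n\to\infty}d(\Sigma_{n,\theta},\Sigma_n^w)=0 .
\]
Thus $q_n^w$ is a monotone function that is arbitrarily close in $L^2$ to functions whose increments vanish on compact subintervals of $I$. This implies \eqref{e:flat}.

Let $M_t^w$ be the conditional mean of $\xi_v$ given $\cF_t$ under the output $\Sigma_n^w$. Differentiating \eqref{e:rec} gives $w\,\partial_w\Phi_t^w=M_t^w$, and $0\le M_t^w\le4w$ because $X\le4$. By \eqref{e:density}, the law of the legs under the output is equivalent to their original law, with densities bounded above and below. Hence \eqref{e:flat} gives $\E|M^w_{t_2}-M^w_{t_1}|\to0$ for each $w$. Since $\Phi^0_t=0$,
\[
\E|\Phi^w_{t_2}-\Phi^w_{t_1}|\le\int_0^w\E|M^{w'}_{t_2}-M^{w'}_{t_1}|\,\frac{dw'}{w'},
\]
and the right side tends to zero by dominated convergence.
\end{proof}

\subsection{Collapsing the levels}
Fix $\eps\in(0,1)$. Choose finitely many closed intervals, each contained in a different flat interval, that cover the union of all flat intervals up to a set of measure $\eps$. Call these the \emph{long cells}. Divide the rest of $[0,1]$ into finitely many \emph{short cells} of length at most $\eps^2$. Off the flat intervals, $q(t)$ determines $t$, apart from countably many exceptions. So outside a set of measure at most $\eps$, the cell containing $t$ is a function of $q(t)$.

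Let $\Sigma_n^\eps$ be the trial with the same process as $\Sigma_n$, but with every exponent rounded up to the nearest endpoint of a cell. Its multi-overlaps depend only on the cells that contain the heights.

\begin{lemma}\label{l:collapse}
We have $\lim_{\eps\to0}\limsup_{n\to\infty}d(\Sigma_n,\Sigma_n^\eps)=0$.
\end{lemma}

\begin{proof}
By Jensen's inequality, the recursion \eqref{e:rec} is nondecreasing in each exponent. We first show that for $0<w\le1$,
\begin{equation}\label{e:gap}
0\le\Psi_{\Sigma_n^\eps}(1+wX)-\Psi_{\Sigma_n}(1+wX)\le C\eps+o(1).
\end{equation}

Begin by rounding only the exponents in the long cells, and let $\Phi'$ solve the resulting recursion. For a long cell $[t_1,t_2]$,
\[
\Phi'_{t_1}=\frac1{t_2}\log\E\big[e^{t_2\Phi'_{t_2}}\,\big|\,\cF_{t_1}\big].
\]
This map leaves $\Phi^w_{t_1}$ unchanged, so \eqref{e:density} gives
\[
\E|\Phi'_{t_1}-\Phi^w_{t_1}|\le C\,\E|\Phi'_{t_2}-\Phi^w_{t_2}|+C\,\E|\Phi^w_{t_2}-\Phi^w_{t_1}| .
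\]
Between the long cells the two recursions are the same, and they are Lipschitz in $L^1$. By Lemma~\ref{l:flat} and downward induction over the long cells, $\E|\Phi'_0-\Phi^w_0|\to0$.

Rounding in the short cells then raises each exponent $m$ to at most $m+\eps^2\le(1+\eps)\max(m,\eps)$. Raising all exponents below $\eps$ to $\eps$ increases $\Psi$ by at most $C\eps$. Indeed, by Hoeffding's lemma the new value is at most $\E\Phi'_\eps+C\eps$, and the old value is at least $\E\Phi'_\eps$. Multiplying all exponents by $1+\eps$ replaces $\Psi(W)$ by $(1+\eps)^{-1}\Psi(W^{1+\eps})$, which is also a change of at most $C\eps$. This proves \eqref{e:gap}.

For $|w|<1/4$, the difference in \eqref{e:gap} is a power series in $w$ whose $k$-th coefficient is bounded by $4^k$. It is therefore also small at $w=-1/8$:
\begin{equation}\label{e:negative}
\lim_{\eps\to0}\limsup_{n\to\infty}\big|\Psi_{\Sigma_n^\eps}(1-X/8)-\Psi_{\Sigma_n}(1-X/8)\big|=0 .
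\end{equation}
For trials $\Sigma$ and $\Sigma'$, let $[\Sigma,\Sigma']=-\Psi(1-X/8)$, where one leg carries $\Sigma$ and the other carries $\Sigma'$. Expanding the logarithm,
\[
[\Sigma,\Sigma']=\sum_{k\ge1}\frac{8^{-k}}k\,\E\big[p_k^\Sigma p_k^{\Sigma'}\big],\qquad p_k^\Sigma=\E\Big[\prod_{a\le k}(1+\xi^a)\,\Big|\,u\Big].
\]
This is an inner product.

Suppose that one leg carries $\Sigma_n^\eps$. Rounding up the exponents of the other leg does not change the order in which the variables are averaged, so it can only increase $\Psi$. Thus $[\Sigma_n^\eps,\Sigma_n]\ge[\Sigma_n^\eps,\Sigma_n^\eps]$, and
\[
\sum_{k\ge1}\frac{8^{-k}}k\,\E\big(p_k^{\Sigma_n}-p_k^{\Sigma_n^\eps}\big)^2\le[\Sigma_n,\Sigma_n]-[\Sigma_n^\eps,\Sigma_n^\eps].
\]
The right side is controlled by \eqref{e:negative}. Since $\sigma=2(1+\xi)-3$, each multi-overlap is a fixed linear combination of the functions $p_j$ evaluated on subsets of its replicas. The lemma follows.
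\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:repro}]
For fixed $\eps$ and $A$, the function $Q_A^{\Sigma_n^\eps}$ is specified by finitely many numbers in $[-1,1]$, one for each assignment of cells to the pairs in $A$. Pass to a diagonal subsequence along which these numbers converge for every $A$ and every $\eps\in\{1/2,1/3,\dots\}$. By Lemma~\ref{l:collapse}, $Q_A^{\Sigma_n}$ is then Cauchy in $L^2$, and its limit is within $o_\eps(1)$ of a bounded function of the cells containing the heights $u_{ab}$, $a,b\in A$. Each height is uniform on $[0,1]$. So outside an event of probability at most $|A|^2\eps$, these cells are functions of the values $q(u_{ab})$. Letting $\eps\to0$ shows that the limit is a function of $(q(u_{ab}))_{a,b\in A}$.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{AL} P.~M. Aronow and P.~Lopatto. Overlap structure of mixed even $p$-spin models. arXiv:2609.17442, 2026.

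\bibitem{AC} A.~Auffinger and W.-K. Chen. The Parisi formula has a unique minimizer. \emph{Comm. Math. Phys.}, 335:1429--1444, 2015.

\bibitem{BS} E.~Bolthausen and A.-S. Sznitman. On Ruelle's probability cascades and an abstract cavity method. \emph{Comm. Math. Phys.}, 197:247--276, 1998.

\bibitem{CKS} W.-K. Chen, H.~Kim, and A.~Sen. Some rigorous results on the L\'evy spin glass model. arXiv:2303.06084, 2023.

\bibitem{CB} P.~Cizeau and J.-P. Bouchaud. Mean field theory of dilute spin-glasses with power-law interactions. \emph{J. Phys. A}, 26:L187--L193, 1993.

\bibitem{FL} S.~Franz and M.~Leone. Replica bounds for optimization problems and diluted spin systems. \emph{J. Stat. Phys.}, 111:535--564, 2003.

\bibitem{JL} A.~Jagannath and P.~Lopatto. Existence of the free energy for heavy-tailed spin glasses. arXiv preprint, November 2022.

\bibitem{Kelly} P.~J. Kelly. A congruence theorem for trees. \emph{Pacific J. Math.}, 7:961--968, 1957.

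\bibitem{MP} M.~M\'ezard and G.~Parisi. The Bethe lattice spin glass revisited. \emph{Eur. Phys. J. B}, 20:217--233, 2001.

\bibitem{OAI} OpenAI. The M\'ezard--Parisi formula for diluted spin glasses. Preprint, \texttt{github.com/openai/math}, September 2026.

\bibitem{Pdiff} D.~Panchenko. On differentiability of the Parisi formula. \emph{Electron. Commun. Probab.}, 13:241--247, 2008.

\bibitem{Pbook} D.~Panchenko. \emph{The Sherrington--Kirkpatrick Model}. Springer, 2013.

\bibitem{Pspin} D.~Panchenko. Spin glass models from the point of view of spin distributions. \emph{Ann. Probab.}, 41:1315--1361, 2013.

\bibitem{PRSB} D.~Panchenko. Structure of finite-RSB asymptotic Gibbs measures in the diluted spin glass models. \emph{J. Stat. Phys.}, 162:1--42, 2016.

\bibitem{PMP} D.~Panchenko. The M\'ezard--Parisi formula. arXiv:2610.39545, 2026.

\bibitem{PFdS} D.~Panchenko. The M\'ezard--Parisi ansatz via the Franz--De Sanctis identities. arXiv:2612.20232, 2026.

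\bibitem{PT} D.~Panchenko and M.~Talagrand. Bounds for diluted mean-fields spin glass models. \emph{Probab. Theory Related Fields}, 130:319--336, 2004.

\bibitem{Ruelle} D.~Ruelle. A mathematical reformulation of Derrida's REM and GREM. \emph{Comm. Math. Phys.}, 108:225--239, 1987.

\end{thebibliography}

\end{document}
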